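# The sharp exponential rate in the Yao–Yao partition problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_d(k)$ be the least $N$ such that every absolutely continuous probability measure on $\mathbb R^d$ has a partition into $N$ convex cells of equal measure, with every hyperplane avoiding at least $k$ cells. We prove that $N_d(k)=(1+k^{2/d})^{d/2}e^{o(d)}$ as $d\to\infty$, uniformly in $k$. In particular, $N_d(1)$ and $N_d(2)$ are both $2^{d/2+o(d)}$. The previous upper bounds were $2^d$ and $3\cdot2^{d-1}$.

## 1. Introduction

A hyperplane *avoids* a convex set if it misses its interior. The known results on $N_d(k)$ are the following.

* Yao and Yao [11] proved $N_d(1)\le 2^d$; see also Lehec [6].
* Roldán-Pensado and Soberón [9] proved $N_d(2)\le 3\cdot2^{d-1}$ and $N_d(1)\ge c\,2^{d/2}$. They also showed that $N_d(k)/k\to1$ as $k\to\infty$ for fixed $d$.
* Manta and Soberón [7] proved $N_d(k)\le(k+1)2^{d-1}$. To my knowledge, this is the best previous upper bound for fixed $k$ and large $d$.

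Thus the base of the exponential growth was known only to lie between $\sqrt2$ and $2$. We close this gap. Put
$$F_d(k)=(1+k^{2/d})^{d/2}.$$

**Theorem 1.** *There is an absolute constant $d_0$ such that for all $d\ge d_0$ and all $k\ge1$,*
$$F_d(k)\le N_d(k)\le F_d(k)\,e^{d^{7/8}}.$$
*Moreover, let $N\ge F_d(k)e^{d^{7/8}}$ be any integer. Then every absolutely continuous probability measure on $\mathbb R^d$ can be divided, by successive hyperplane cuts, into $N$ convex cells of equal measure so that every hyperplane avoids at least $k$ cells.*

The upper bound is the new result. The lower bound follows from the spherical cap argument of [9] and uses a smooth positive density.

For example, $N_d(k)=2^{d/2+o(d)}$ whenever $k=e^{o(d)}$. With the $2^d$ cells that Yao and Yao use to avoid one cell, every hyperplane can be made to avoid $3^{d/2-o(d)}$ cells. The constant $d_0$ is large, and no improvement is claimed in small dimensions.

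The proof also solves the $(\alpha,\beta)$ problem of [9] up to subexponential factors.

**Theorem 2.** *Let $d\ge d_0$, and let $\alpha,\beta>0$ satisfy $\alpha^{2/d}+\beta^{2/d}\le1$. Any finite families $X,Y$ of nonzero vectors in $\mathbb R^{d+1}$ have subfamilies $A,B$ with*
$$|A|\ge \alpha e^{-d^{7/8}}|X|,\qquad |B|\ge\beta e^{-d^{7/8}}|Y|$$
*such that the inner products between $A$ and $B$ are all nonnegative or all nonpositive.*

The curve $\alpha^{2/d}+\beta^{2/d}=1$ matches the spherical cap obstruction of [9]. In particular, a matrix of sign-rank $r$ has a monochromatic rectangle containing a $2^{-r/2-o(r)}$ fraction of its rows and of its columns. The bound of Alon, Pach, Pinchasi, Radoičić and Sharir [1] is $2^{-r-1}$.

**Method.** Given points and affine functions, we compare the average value of the functions with the product of two radii: that of the points and that of the gradients. Once this ratio exceeds $1$, many of the functions are essentially nonnegative on a polyhedron containing many of the points. A density-increment argument makes the points and gradients well spread (§3). Cutting both in the same random direction then increases the ratio at the optimal rate (§4). We iterate this step (§5) and convert the result into an exact equipartition that works for all hyperplanes (§6).

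The random cutting step was suggested by Eldan's stochastic localization [3], although no result about that process is used. The iteration starts from Forster's isotropic position [4]. Bindua, Hatami, Karimi and Robere [2] recently used this position for a different avoidance theorem, which gives $d$ sets of density $d^{-O(d)}$. The passage to all hyperplanes uses the double sampling method of [10, 5].

## 2. A discrete statement

Throughout, $d$ is sufficiently large and all implied constants are absolute. A quantity is *negligible* if it is $O_c(d^{-c})$ for every fixed $c$. Finite families are counted with multiplicity and carry the uniform distribution.

A *binary space partition* (BSP) is a finite rooted binary tree with an affine function $f$ at each internal node. A point goes to the first child if $f\ge0$ there, and to the second child otherwise. We identify each leaf with the convex set of points that reach it. The BSP is *linear* if all its functions are linear. Set
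$$\Lambda=\left\lceil \exp(d^{6/7}\log^3d)\right\rceil .$$

**Proposition 3.** *Let $1/d\le\rho\le1$, and put*
$$\alpha=\Big(\frac{\rho}{1+\rho}\Big)^{d/2},\qquad \beta=\Big(\frac1{1+\rho}\Big)^{d/2}.$$
*Let $X\subset\mathbb R^{d+1}$ be a finite set of at least $2(d+1)$ vectors, any $d+1$ of which are linearly independent. Let $Y$ be a nonempty finite family of nonzero vectors. Then there are a sign $\pm$ and a linear BSP of depth at most $\Lambda$ with the following property.*

*Call a leaf heavy if it contains at least $\alpha|X|/\Lambda$ points of $X$. For at least $|Y|/\Lambda$ members $y$ of $Y$, the heavy leaves on which $\pm\langle\cdot,y\rangle\ge0$ everywhere contain in total at least $\beta|X|/\Lambda$ points of $X$.*

The proof occupies §§3–5 and uses the parameters
$$K=d^{6/7},\quad \lambda=1/K,\quad s=d^{1/7},\quad \zeta=K^{-1/2}\log d,\quad \varepsilon=s^2\zeta=d^{-1/7}\log d .$$
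Note that $s^2\le\sqrt K$ and $\lambda\le\varepsilon s^2/d$.

## 3. Regular pairs

A *pair* $(A,B)$ consists of a nonempty finite set $A\subset\mathbb R^d$ and a nonempty finite family $B$ of affine functions. Let $\bar x$ and $\bar h$ be their averages, and let $\nabla B$ be the family of gradients. Writing $\operatorname{rad}$ for the radius of the smallest enclosing Euclidean ball, define
$$\gamma(A,B)=\mathbb E_{x\in A,\,h\in B}\,h(x),\qquad 
R(A,B)=\inf_{T\in GL_d}\operatorname{rad}(TA)\operatorname{rad}(T^{-\top}\nabla B).$$
Put $\kappa(A,B)=\min\{2,\gamma/R\}$ if $\gamma>0$, where $\gamma/0=\infty$. Put $\kappa(A,B)=0$ if $\gamma\le0$.

The number $\kappa$ is invariant under affine changes of coordinates and under multiplying all the functions by one positive constant. Passing to a subpair does not increase $R$. Also,
$$\kappa(A,B)\le c<2\quad\Longrightarrow\quad\gamma(A,B)\le cR(A,B).\tag{1}$$
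Write $\xi_x=x-\bar x$, $\eta_h=\nabla h-\nabla\bar h$ and $u(x,h)=\langle\xi_x,\eta_h\rangle$. Then $u$ has mean zero on $A\times B$, and for every $x\in\mathbb R^d$,
$$h(x)=\bar h(x)+h(\bar x)-\gamma+u(x,h).\tag{2}$$

Call $(A,B)$ *regular* if it maximizes $\kappa(A',B')(|A'||B'|)^\lambda$ among its own subpairs $(A',B')$. By choosing a maximizer, we see that every pair with $\kappa>0$ has a regular subpair $(A^*,B^*)$ whose value $\kappa^*$ satisfies
$$\kappa^*\ge\kappa,\qquad \frac{|A^*||B^*|}{|A||B|}\ge\Big(\frac{\kappa}{\kappa^*}\Big)^K.\tag{3}$$

Suppose that $(A,B)$ is regular and $d^{-4}\le\kappa\le1$. Then $R>0$, so $|A|,|B|\ge2$. After changing coordinates and scaling the functions, we may assume that $A$ and $\nabla B$ lie in unit balls with centres $a$ and $b$, and that $1-\lambda\le R\le1$. We call such a pair *normalized*. It has $\gamma\ge(1-\lambda)\kappa$.

**Lemma 4.** *A normalized pair has the following properties.*

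**(a)** *For all $x\in A$ and $h\in B$, we have $h(x)\ge(1-3\lambda)\kappa+u(x,h)$.*

**(b)** *We have $|\bar x-a|=O(K^{-1/2})$, and hence $|\xi_x|\le1+\zeta$ on $A$. The set $A_0=\{x\in A:|\xi_x|\ge1-\zeta\}$ omits a negligible fraction of $A$. There are absolute constants $C,c>0$ such that*
$$\mathbb P_x\big(|\langle\xi_x,v\rangle|\ge z\big)\le Ce^{-cKz^2}\qquad(|v|\le2,\ z\ge0).\tag{4}$$
*The same statements hold for $\nabla\bar h-b$, the vectors $\eta_h$, and $B_0=\{h\in B:|\eta_h|\ge1-\zeta\}$.*

**(c)** *$\mathbb E\,u^2\ge(1-O(\varepsilon))/d$.*

*Proof.* (a) Let $m=|A|$ and $x\in A$. Regularity gives
$$\kappa(A\setminus\{x\},B)\le\kappa\Big(\frac m{m-1}\Big)^\lambda\le\kappa\Big(1+\frac\lambda{m-1}\Big)<2 .$$
By (1),
$$\gamma+\frac{\gamma-\bar h(x)}{m-1}=\gamma(A\setminus\{x\},B)\le\gamma\Big(1+\frac\lambda{m-1}\Big).$$
Thus $\bar h(x)\ge(1-\lambda)\gamma$. Deleting a function instead gives $h(\bar x)\ge(1-\lambda)\gamma$. Now apply (2).

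(b) Let a nonempty set $A'\subset A$ lie in a ball of radius $r\ge1/2$. Then $R(A',B)\le r$, and the proof of (a) gives $\gamma(A',B)\ge(1-\lambda)^2\kappa$. Hence $\kappa(A',B)\ge(1-\lambda)^2\kappa/r$. Regularity yields
$$|A'|/|A|\le(1-\lambda)^{-2K}r^K\le16r^K.\tag{5}$$
Taking $r=1-\zeta$ proves the assertion about $A_0$.

For a unit vector $v$ and $0\le z\le1$, the points of $A$ with $\langle x-a,v\rangle\ge z$ lie within distance $\sqrt{1-z^2}\le e^{-z^2/2}$ of $a+zv$. By (5), they form a fraction at most $16e^{-Kz^2/2}$ of $A$. For $z>1$ there are no such points. Integrating this tail bound gives $|\bar x-a|=O(K^{-1/2})$, and recentring gives (4). The argument for $B$ is identical.

(c) Let $T=(\mathbb E\,\xi\xi^\top+d^{-3}I)^{-1/2}$. Then $\mathbb E|T\xi|^2\le d$, and
$$S:=\mathbb E|T^{-1}\eta|^2=\mathbb E\,u^2+d^{-3}\mathbb E|\eta|^2>0 .$$
Let $f_1(x)$ and $f_2(h)$ be $|T\xi_x|/\sqrt d$ and $|T^{-1}\eta_h|/\sqrt S$, rounded up to multiples of $1/d$. Both have mean at most $1+1/d$.

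Partition $A$ and $B$ into the level sets of $f_1$ and $f_2$, and discard the level sets of density below $d^{-15}$. This discards a fraction $O(d^{-7})$ of each family. Indeed, Markov's inequality handles the values above $d^7$, and there are at most $d^8+1$ other values. Let $(A^\circ,B^\circ)$ be the remaining pair. Since $\mathbb Eu=0$ and $|u|\le2$, part (a) gives
$$\gamma(A^\circ,B^\circ)\ge(1-3\lambda)\kappa-O(d^{-7})\ge(1-4\lambda)\kappa .$$

For retained level sets $A',B'$ with values $f_1,f_2$, we have $R(A',B')\le\sqrt{dS}\,f_1f_2$. Regularity gives $\kappa(A',B')\le d^{30\lambda}\kappa<2$. Applying (1) and averaging over the retained level sets, we get
$$\gamma(A^\circ,B^\circ)\le d^{30\lambda}\kappa\sqrt{dS}\,\big(1+O(1/d)\big).$$
Therefore $dS\ge1-O(\lambda\log d)$, which implies (c). ∎

## 4. Splitting a regular pair

**Lemma 5.** *There is an absolute constant $C_0$ with the following property. Let $(A,B)$ be regular with $d^{-4}\le\kappa\le1$. Let $1\le t\le s$, and put $p=e^{-s^2/2}$ and $q=e^{-t^2/2}$. Then there are at least $d^{-7}/p$ subpairs $(A_i,B_i)$ such that:*

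1. *the sets $A_i$ are contained in distinct leaves of a BSP of depth at most $1/p$;*
2. *$|A_i|\ge d^{-3}p|A|$ and $|B_i|\ge d^{-3}q|B|$;*
3. *each member of $B$ belongs to at most $2q/p$ of the $B_i$;*
4. *$\displaystyle \kappa(A_i,B_i)\ge\kappa+(1-C_0\varepsilon)\Big(\frac{st}d+\kappa\,\frac{s^2+t^2}{2d}\Big)$.*

*Proof.* We may assume that the pair is normalized. Let $\varphi$ and $\Psi$ be the density and the upper tail of the standard normal law. Recall that
$$\varphi(z)/(2z)\le\Psi(z)\le\varphi(z)/z\qquad(z\ge1).\tag{6}$$
For a standard Gaussian vector $g\in\mathbb R^d$, put
$$A_g=\{x\in A_0:\langle g,\xi_x\rangle\ge s|\xi_x|\},\qquad B_g=\{h\in B_0:\langle g,\eta_h\rangle\ge t|\eta_h|\},$$
$$U=\frac{|A_g|}{\Psi(s)|A|},\qquad V=\frac{|B_g|}{\Psi(t)|B|}.$$
Then $\mathbb EU\le1$ and $\mathbb EV\le1$.

**Step 1: fourth moments.** Write $\hat\xi=\xi/|\xi|$. By (6) and the inequality $\mathbf 1_{z\ge s}\le e^{sz-s^2}$,
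$$U\le6s\,\mathbb E_x\big[\mathbf 1_{A_0}(x)\,e^{s\langle g,\hat\xi_x\rangle-s^2/2}\big].$$
For $x_1,\dots,x_4\in A_0$, the Gaussian expectation of the product of the four exponentials is $\exp\big(s^2\sum_{i<j}\langle\hat\xi_{x_i},\hat\xi_{x_j}\rangle\big)$. Hölder's inequality for these six factors gives
$$\mathbb EU^4\le(6s)^4\,\mathbb E_{x,x'}\,e^{12s^2|\langle\xi_x,\xi_{x'}\rangle|}=O(s^4),$$
where the last step uses (4) and $s^2\le\sqrt K$. Likewise $\mathbb EV^4=O(s^4)$.

**Step 2: correlation.** Put
$$W(x,h)=\frac{\mathbb P_g(x\in A_g,\ h\in B_g)}{\Psi(s)\Psi(t)}.$$
This vanishes outside $A_0\times B_0$. On $A_0\times B_0$ it equals $G(r)$, where
$$r=\frac{u}{|\xi_x||\eta_h|}=(1+O(\zeta))u,\qquad G(r)=\frac{\mathbb P(Z_1\ge s,\ Z_2\ge t)}{\Psi(s)\Psi(t)},$$
and $Z_1,Z_2$ are jointly Gaussian standard variables with correlation $r$. We have $G(0)=1$. Plackett's identity [8] says that the $r$-derivative of the numerator is the joint density at $(s,t)$. Thus, for $|r|<1$,
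$$G'(r)=\frac{1}{2\pi\sqrt{1-r^2}\,\Psi(s)\Psi(t)}\exp\Big(-\frac{s^2-2rst+t^2}{2(1-r^2)}\Big)>0 .$$
For $|r|\le2\zeta$, this equals $(1+O(\varepsilon))\varphi(s)\varphi(t)/(\Psi(s)\Psi(t))$. By (6),
$$(1-O(\varepsilon))st\le G'(r)\le5st\qquad(|r|\le2\zeta).\tag{7}$$
The exponential bound used in Step 1 also gives $G(r)\le36st\,e^{str}$ for all $r$.

By (4), $\mathbb P(|u|>\zeta)$ is negligible and $\mathbb Ee^{4st|u|}=O(1)$. By Cauchy–Schwarz, the pairs with $|u|>\zeta$ contribute negligibly to $\mathbb EW$. On the other pairs, (7) gives $W\le1+10st\zeta$. Hence
$$\mathbb EW\le1+O(\varepsilon).$$

On $A_0\times B_0$ we always have $u(G(r)-1)\ge0$. When also $|u|\le\zeta$, (7) gives $u(G(r)-1)\ge(1-O(\varepsilon))st\,u^2$. The function $u$ is bounded and has mean zero, and the exceptional sets have negligible density. Lemma 4(c) therefore yields
$$\mathbb E[uW]\ge(1-O(\varepsilon))\,st/d .$$

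Set $\Delta=(1-C_1\varepsilon)st/d$, where $C_1$ is a sufficiently large absolute constant, and define
$$Z(g)=\frac{\mathbb E_{x,h}\big[\mathbf 1_{A_g}(x)\mathbf 1_{B_g}(h)\,(u(x,h)-\Delta)\big]}{\Psi(s)\Psi(t)} .$$
Then $\mathbb EZ=\mathbb E[uW]-\Delta\,\mathbb EW\ge\varepsilon st/d\ge2/d$. Also $|Z|\le2UV$, so Step 1 gives $\mathbb EZ^2=O(s^4)\le d$.

**Step 3: good directions.** Call $g$ *good* if $Z>0$, $U\ge d^{-2}$, $V\ge d^{-2}$, and
$$|g|^2\le(1+\varepsilon)d,\qquad|\langle g,\bar x-a\rangle|\le\zeta,\qquad|\langle g,\nabla\bar h-b\rangle|\le\zeta .$$
The three displayed conditions fail with negligible probability, by Gaussian tail bounds and Lemma 4(b). By Cauchy–Schwarz, their failure contributes negligibly to $\mathbb E|Z|$. Each of the events $U<d^{-2}$ and $V<d^{-2}$ contributes at most $2d^{-2}$. Thus $\mathbb E[Z\mathbf 1_{\rm good}]\ge1/d$, and Cauchy–Schwarz gives
$$\mathbb P(g\text{ is good})\ge d^{-3}.\tag{8}$$

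Let $g$ be good. Then the average of $u$ on $A_g\times B_g$ exceeds $\Delta$. For $x\in A_g$ we have $\langle g,x-a\rangle\ge s(1-2\zeta)$, so
$$\Big|x-a-\frac sd\,g\Big|^2\le1-\frac{2s^2}d(1-2\zeta)+\frac{s^2}d(1+\varepsilon)=1-(1-O(\varepsilon))\frac{s^2}d .$$
The same calculation applies to $\nabla B_g$, with $t$ in place of $s$. Therefore
$$R(A_g,B_g)\le\exp\Big(-(1-O(\varepsilon))\frac{s^2+t^2}{2d}\Big).\tag{9}$$

**Step 4: separating the pieces.** The set $A_g$ lies in the half-space
$$H_g=\{z:\langle g,z-\bar x\rangle\ge s(1-\zeta)\}.$$
For every $x\in A$ and $h\in B$,
$$\mathbb P(x\in H_g)\le\Psi\Big(s\,\frac{1-\zeta}{1+\zeta}\Big)\le p,\qquad\mathbb P(h\in B_g)\le q .$$
By (8), conditioning on $g$ being good multiplies these bounds by at most $d^3$.

Draw $g_1,\dots,g_M$ independently from this conditional law, where $M=\lfloor d^{-6}/p\rfloor$. Define
$$A_i=A_{g_i}\setminus\bigcup_{j<i}H_{g_j},\qquad B_i=\big\{h\in B_{g_i}:\#\{j<i:h\in B_{g_j}\}<q/p\big\}.$$
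Given $g_i$, each element of $A_{g_i}$ or $B_{g_i}$ is deleted with probability at most $Md^3p\le d^{-3}$. This follows from the union bound for points and from Markov's inequality for functions. Hence, with probability at least $1-2/d$, each of $A_{g_i}$ and $B_{g_i}$ loses a fraction at most $d^{-2}$. Fix an outcome in which this holds for at least $M/2\ge d^{-7}/p$ indices, and keep those indices.

Testing $H_{g_1},H_{g_2},\dots$ in turn, and stopping at the first one that contains the point, gives the BSP in property 1. Property 2 follows from $U,V\ge d^{-2}$ and (6). Property 3 holds because $\lceil q/p\rceil\le2q/p$.

Finally, the average of $u$ on $A_i\times B_i$ is at least $\Delta-O(d^{-2})$. By Lemma 4(a),
$$\gamma(A_i,B_i)\ge(1-3\lambda)\kappa+(1-O(\varepsilon))\,st/d .$$
Divide by the bound (9) and use $\lambda\le\varepsilon s^2/d$. This gives property 4, whose right side is less than $2$. ∎

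## 5. Proofs of Proposition 3 and Theorem 2

Call a pair *bounded* if $|h(x)|\le d$ on $A\times B$. Call a set *$h$-positive* if $h\ge-d^{-4}$ everywhere on it. Put $L=e^{d^{2/3}}$.

### 5.1. The last step

**Lemma 6.** *Let $(A,B)$ be bounded with $\kappa>1$. Then some intersection $Q$ of at most $L$ closed half-spaces contains at least $|A|/L$ points of $A$ and is $h$-positive for at least $|B|/L$ members $h$ of $B$.*

*Proof.* Since $R<\gamma$, we can choose coordinates in which $A$ and $\nabla B$ both have radius at most $\sqrt\gamma$. Then $\mathbb E|\xi|^2\le\gamma$, $\mathbb E|\eta|^2\le\gamma$, and $|\xi_x|^2\le4d$ on $A$. Put
$$f_1(z)=\bar h(z)-\tfrac12|z-\bar x|^2-\tfrac\gamma2,\qquad f_2(h)=h(\bar x)-\tfrac12|\eta_h|^2-\tfrac\gamma2 .$$
By (2), $h(z)\ge f_1(z)+f_2(h)$ for all $z\in\mathbb R^d$. On $A$ and $B$ respectively, $f_1$ and $f_2$ are at most $d$ and have nonnegative mean. Hence
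$$A'=\{x\in A:f_1(x)\ge-d^{-5}\},\qquad B'=\{h\in B:f_2(h)\ge-d^{-5}\}$$
both have density at least $d^{-7}$.

Divide the coordinates into at most $\lceil\sqrt d\rceil$ blocks, each of size at most $\lceil\sqrt d\rceil$. For $x\in A'$, round the squared norm of the $j$th block of $\xi_x$ up to a multiple $r_j^2$ of $d^{-6}$. There are $e^{O(\sqrt d\log d)}$ possible sequences $(r_j)$. Fix the most frequent one, let $A''$ be the corresponding set of points, and put $r^2=\sum_jr_j^2$. On $A''$ we have $r^2\le|\xi_x|^2+d^{-5}\le5d$.

In the unit sphere of the $j$th block, choose a $d^{-7}$-net $\mathcal N_j$ of size $e^{O(\sqrt d\log d)}$. Define $Q$ by the inequalities
$$\langle v,z-\bar x\rangle\le r_j\quad(v\in\mathcal N_j,\text{ all }j),\qquad\bar h(z)\ge\tfrac12r^2+\tfrac\gamma2-2d^{-5}.$$
Then $A''\subset Q$. For $z\in Q$ we have $|z-\bar x|^2\le(1-d^{-7})^{-2}r^2\le r^2+d^{-5}$, so $f_1(z)\ge-3d^{-5}$. Thus $h\ge-4d^{-5}\ge-d^{-4}$ on $Q$ for every $h\in B'$. ∎

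### 5.2. Choosing the thresholds

Let $\rho,\alpha,\beta$ be as in Proposition 3. Put $\sigma_*=\log(1+1/\rho)$, and for $\sigma\ge0$ define
$$v(\sigma)=1-\rho+\rho e^{-\sigma},\qquad\omega(\sigma)=\frac{\rho e^{-\sigma}}{v(\sigma)},\qquad\chi(\sigma)=\frac{\sqrt\rho\,(1-e^{-\sigma})}{\sqrt{e^{-\sigma}v(\sigma)}} .$$
The function $\omega=-v'/v$ is nonincreasing with values in $(0,1]$. Direct calculation gives
$$\chi(0)=0,\qquad\chi(\sigma_*)=1,\qquad\chi'=\sqrt\omega+\frac{1+\omega}2\,\chi,\qquad\int_0^{\sigma_*}\omega=\log(1+\rho).$$
Set
$$\delta=(1-(C_0+1)\varepsilon)\frac{s^2}d,\qquad J=\lfloor\sigma_*/\delta\rfloor+1=O(d^{5/7}\log d),$$
$$\chi_j=\chi(j\delta),\qquad\omega_j=\omega(j\delta),\qquad t_j=\max\{1,s\sqrt{\omega_j}\}.$$
Then $\chi_J>1$. Since $\chi$ increases and $\omega$ does not, the differential equation gives
$$(1-\delta)(\chi_{j+1}-\chi_j)\le\delta\Big(\sqrt{\omega_j}+\frac{1+\omega_j}2\,\chi_j\Big).$$
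As $\delta\le\varepsilon$, it follows that
$$\chi_{j+1}\le\chi_j+(1-C_0\varepsilon)\Big(\frac{st_j}d+\chi_j\,\frac{s^2+t_j^2}{2d}\Big).\tag{10}$$

Let $p=e^{-s^2/2}$ and $q_j=e^{-t_j^2/2}$, and put
$$\alpha_j=p^{J-j},\qquad\beta_j=\prod_{i=j}^{J-1}q_i .$$
We have $Js^2\le s^2(1+\sigma_*/\delta)$ and $\sum_{j<J}t_j^2\le J+s^2\big(1+\delta^{-1}\log(1+\rho)\big)$. Consequently
$$\alpha_0\ge\alpha\,e^{-O(d^{6/7}\log^2d)},\qquad\beta_0\ge\beta\,e^{-O(d^{6/7}\log^2d)}.\tag{11}$$

### 5.3. The iteration

Put $\theta_j(\kappa)=L^{-2}d^{-14(J-j)}(\kappa/2)^K$.

**Lemma 7.** *Let $0\le j\le J$, let $(A,B)$ be bounded with $\kappa\ge\max\{d^{-4},\chi_j\}$, and put $\theta=\theta_j(\kappa)$. Then there are a BSP of depth at most $(J-j+1)L$ and a function $w:B\to[0,1]$ of mean at least $\theta$ with the following property.*

*For each $h\in B$, at least $w(h)\beta_j|A|$ points of $A$ lie in leaves that are $h$-positive and contain at least $\theta\alpha_j|A|$ points of $A$ each.*

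*Proof.* We use downward induction on $j$.

For each $j$ it suffices to treat regular pairs. Indeed, take $(A^*,B^*)$ as in (3), with its BSP and its function $w^*$. Keep the BSP, and put $w=(|A^*|/|A|)\,w^*$ on $B^*$ and $w=0$ elsewhere. The required bounds follow from
$$\frac{|A^*||B^*|}{|A||B|}\,\theta_j(\kappa^*)\ge\theta_j(\kappa).$$

So let $(A,B)$ be regular. If $\kappa>1$, which is always the case when $j=J$, apply Lemma 6. Test the inequalities defining $Q$ in turn, so that $Q$ is a leaf. Put $w(h)=1/L$ if $Q$ is $h$-positive, and $w(h)=0$ otherwise. The mean of $w$ is at least $L^{-2}\ge\theta$, and the conclusion follows.

If $\kappa\le1$, then $j<J$. Apply Lemma 5 with $t=t_j$. By (10), each resulting pair has $\kappa_i\ge\max\{\kappa,\chi_{j+1}\}$. So the induction hypothesis applies to it, and $\theta_{j+1}(\kappa_i)\ge d^{14}\theta$. Attach its BSP at the leaf containing $A_i$. The depth bound holds because $1/p\le L$.

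After attachment, a leaf counted for $(A_i,B_i)$ and $h$ remains $h$-positive and keeps its points of $A_i$. It therefore contains at least
$$d^{14}\theta\,\alpha_{j+1}\,d^{-3}p|A|\ge\theta\alpha_j|A|$$
points of $A$. Extend the functions $w_i$ by zero to $B$, and set
$$w=\frac{p}{2d^3q_j}\sum_iw_i .$$
Property 3 of Lemma 5 gives $w\le1$. The $A_i$ are disjoint, so the number of points counted for $h$ is at least
$$\sum_iw_i(h)\,\beta_{j+1}\,d^{-3}p|A|\ge w(h)\beta_j|A|.$$
Finally,
$$\mathbb Ew\ge\frac p{2d^3q_j}\cdot\frac{d^{-7}}p\cdot d^{-3}q_j\cdot d^{14}\theta\ge\theta .\qquad∎$$

### 5.4. Starting the iteration

*Proof of Proposition 3.* Put $n=d+1$. Forster's theorem [4] states that, under our assumptions on $X$, there is an invertible matrix $T$ with
$$\mathbb E_{x\in X}\frac{(Tx)(Tx)^\top}{|Tx|^2}=\frac1nI .$$
The proposition is invariant under applying $T$ to $X$ and $T^{-\top}$ to $Y$, and under positive rescaling of individual vectors. We may therefore assume that all vectors have length $1$ and that $\mathbb E\langle x,y\rangle^2=1/n$.

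Classify each $x\in X$ by the position and sign of a coordinate of largest absolute value. One of the $2n$ classes, $X'$, satisfies
$$\mathbb E\big[\mathbf 1_{X'}(x)\langle x,y\rangle^2\big]\ge\frac1{2n^2}.$$
After a signed permutation of the coordinates, the distinguished coordinate is $x_0>0$. Replace each $x\in X'$ by $x/x_0$. The last inequality persists, and now $X'\subset\{1\}\times[-1,1]^d$.

Expanding one factor $\langle x,y\rangle$, we find a coordinate $i$ with
$$\mathbb E\big[\mathbf 1_{X'}(x)\,x_iy_i\langle x,y\rangle\big]\ge\frac1{2n^3}.$$
This expression is bilinear in the weights $x_i,y_i\in[-1,1]$, so the weights can be replaced by signs without decreasing it. The signs divide $X'\times Y$ into four rectangles. For one of them, $A\times Y'$, and for a suitable sign,
$$\pm\,\mathbb E\big[\mathbf 1_A(x)\mathbf 1_{Y'}(y)\langle x,y\rangle\big]\ge\frac1{8n^3}.$$
Since $|\langle x,y\rangle|\le\sqrt n$, both $A$ and $Y'$ have density at least $d^{-4}$.

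Identify the hyperplane $\{x_0=1\}$ with $\mathbb R^d$, and let $B$ consist of the functions
$$h_y(z)=\pm\langle(1,z),y\rangle-d^{-4}\qquad(y\in Y').$$
The pair $(A,B)$ is bounded, with $\gamma\ge d^{-3}/9$ and $R\le\sqrt d$. Thus $\kappa\ge d^{-4}$. Lemma 7 applies with $j=0$ and $\theta\ge e^{-O(d^{6/7}\log d)}$. At least $\theta|B|/2$ members of $B$ have $w\ge\theta/2$.

Extend the functions of the resulting BSP linearly to $\mathbb R^{d+1}$, and add a root that separates off $\{x_0\le0\}$. An $h_y$-positive leaf $Q$ becomes the cone $\{c(1,z):c>0,\ z\in Q\}$, on which $\pm\langle\cdot,y\rangle\ge0$. The depth is at most $(J+1)L+1\le\Lambda$. By (11), all the losses are factors $e^{O(d^{6/7}\log^2d)}\le\Lambda$. ∎

*Proof of Theorem 2.* Denote the parameters of the theorem by $\alpha',\beta'$. By monotonicity and symmetry, we may assume that $(\alpha')^{2/d}+(\beta')^{2/d}=1$ and $\alpha'\le\beta'$. Take $\rho=\max\{(\alpha'/\beta')^{2/d},1/d\}$. The parameters of Proposition 3 then satisfy $\alpha\ge\alpha'$ and $\beta\ge\beta'/2$.

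Suppose that $X$ satisfies the assumptions of the proposition. Averaging over the heavy leaves, weighted by their numbers of points, gives a heavy leaf on which $\pm\langle\cdot,y\rangle\ge0$ for at least $\beta|Y|/\Lambda^2$ members of $Y$. This suffices because $2\Lambda^2\le e^{d^{7/8}}$.

For general $X$, replace each vector by $2(d+1)$ generically perturbed copies and let the perturbation tend to zero. The sign and the index sets are constant along a subsequence, and the weak inequalities pass to the limit. ∎

## 6. The upper bound in Theorem 1

Let $\mu$ be an absolutely continuous probability measure on $\mathbb R^d$. An *$n$-equipartition* is a BSP with exactly $n$ leaves, each of measure $1/n$. Its cells are the closures of its leaves. It *serves* a hyperplane if that hyperplane avoids at least $k$ cells.

Until §6.3, assume that $k\le d^{d/2}$, and take $\rho=k^{-2/d}$. The parameters of Proposition 3 are then $\alpha=1/F_d(k)$ and $\beta=k/F_d(k)$. Put
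$$n=\lceil4\Lambda^2F_d(k)\rceil ,$$
so that $\log n=O(d\log d)$.

### 6.1. Serving many hyperplanes

**Lemma 8.** *For every such $\mu$ and every finite family $Y$ of hyperplanes, some $n$-equipartition of $\mu$ serves at least $|Y|/\Lambda$ members of $Y$.*

*Proof.* Intersections of at most $\Lambda$ half-spaces form a class of finite VC-dimension. By the Vapnik–Chervonenkis theorem [10], empirical measures converge to $\mu$ uniformly on this class. So there is an arbitrarily large finite set $X$ in general position such that
$$\Big|\frac{|X\cap Q|}{|X|}-\mu(Q)\Big|\le\frac\alpha{2\Lambda}$$
for every such intersection $Q$.

Apply Proposition 3 to $\{1\}\times X$ and the coefficient vectors of the hyperplanes. Restrict the BSP to $\{1\}\times\mathbb R^d$ and suppress any constant tests. Each heavy leaf $Q$ has $\mu(Q)\ge|X\cap Q|/(2|X|)\ge\alpha/(2\Lambda)$. For at least $|Y|/\Lambda$ hyperplanes, the avoided heavy leaves have total measure at least $\beta/(2\Lambda)$.

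We now round this BSP from the root down, passing to each node a convex region whose measure is a multiple of $1/n$. The root receives $\mathbb R^d$. At a node with test $f$, consider the division of its region into slabs of measure $1/n$ parallel to $\{f=0\}$. At most one slab has points strictly on both sides of $\{f=0\}$; if there is one, make it a final cell. Pass the union of the remaining slabs on each side to the corresponding child, omitting a child that receives nothing. This takes at most two cuts. At a leaf, slice the received region into cells of measure $1/n$.

The result is an $n$-equipartition. An original leaf loses measure at most $1/n$ at each of its ancestors. Hence the closure of a heavy leaf $Q$ contains at least $n\mu(Q)-\Lambda\ge n\mu(Q)/2$ cells. Each of the hyperplanes above therefore avoids at least $n\beta/(4\Lambda)\ge k$ cells. ∎

### 6.2. Serving all hyperplanes

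**Lemma 9.** *Some $\Lambda^2n$-equipartition of $\mu$ serves every hyperplane.*

*Proof.* First fix a finite set $Y$ of hyperplanes. Divide $\mathbb R^d$ into $\Lambda^2$ parallel slabs of equal measure, and let $\mu_i$ be the normalized restriction of $\mu$ to the $i$th slab.

Lemma 8 allows multiplicities, so it holds for all rational probability weights on $Y$. Since $Y$ has finitely many subsets, it holds for all probability weights. By the minimax theorem, there is for each $i$ a finitely supported distribution on $n$-equipartitions of $\mu_i$ that serves each $H\in Y$ with probability at least $1/\Lambda$.

Draw two partitions $\mathcal P_i,\mathcal P_i'$ from the $i$th distribution, with all draws independent. Consider the following events.

* $E_1$: some $H\in Y$ is served by none of the $\mathcal P_i$.
* $E_2$: some $H\in Y$ is served by none of the $\mathcal P_i$ and by at least $\Lambda/2$ of the $\mathcal P_i'$.

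For fixed $H$, the number of $\mathcal P_i'$ serving $H$ has mean at least $\Lambda$ and variance at most its mean. Chebyshev's inequality gives $\mathbb P(E_2)\ge\mathbb P(E_1)/2$.

Now fix all the partitions and swap each pair $\mathcal P_i,\mathcal P_i'$ independently with probability $1/2$. This preserves their joint law. A fixed $H$ witnesses $E_2$ after the swaps with probability at most $2^{-\Lambda/2}$.

Whether $H$ is a witness depends only on which of the $2\Lambda^2n$ cells it avoids, so we count these avoidance patterns. Each cell has at most $n$ facets. It is therefore the sum of the convex hull of some points and the cone spanned by some vectors, with at most $(n+1)^d+2d$ generators in total. Whether $\{h=0\}$ avoids the cell is determined by the signs of $h$ at these points and of its linear part at these vectors. These are signs of linear functionals of $h\in\mathbb R^{d+1}$, and $S$ such functionals have at most $(2S+1)^{d+1}$ sign patterns. So there are $e^{O(d^3\log d)}$ avoidance patterns, and
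$$\mathbb P(E_1)\le2\,e^{O(d^3\log d)}\,2^{-\Lambda/2}<1 .$$
Choose an outcome outside $E_1$, and use $\mathcal P_i$ inside the $i$th slab. This gives a $\Lambda^2n$-equipartition of $\mu$ serving all of $Y$.

Finally, let $H_1,H_2,\dots$ be a dense sequence of hyperplanes. For each $m$, take a $\Lambda^2n$-equipartition serving $H_1,\dots,H_m$, and scale its tests to have unit coefficient vectors. Along a subsequence, the tree is constant and each test converges to a nonzero affine function.

Every point outside the zero sets of the limiting tests eventually stays in its limiting leaf. By dominated convergence, the limit is a $\Lambda^2n$-equipartition. The interior of a limiting cell is defined by strict inequalities. Hence a hyperplane meeting it also meets the interior of the corresponding cell for all large $m$ in the subsequence. So the limit serves every $H_i$. The set of hyperplanes that it fails to serve is open, and is therefore empty. ∎

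### 6.3. All values of $k$ and $N$

Let $k\ge1$ be arbitrary. Put $k_0=\min\{k,\lfloor d^{d/2}\rfloor\}$ and $m=\lceil k/k_0\rceil$. Then
$$mF_d(k_0)\le4F_d(k).$$
This is trivial if $k=k_0$. Otherwise it follows from $F_d(k_0)\le(d+1)^{d/2}\le2k_0$ and $k\le F_d(k)$.

Lemma 9 for $k_0$ uses $N_0\le5\Lambda^4F_d(k_0)$ cells. Since $20\Lambda^4\le e^{d^{7/8}}$, every integer $N\ge F_d(k)e^{d^{7/8}}$ satisfies $N\ge mN_0$.

Choose a half-space of measure $mN_0/N$, or the whole space if $N=mN_0$. Partition it by applying Lemma 9 to the normalized restriction of $\mu$, and slice each resulting cell into $m$ parts of equal measure. Slice the complement into $N-mN_0$ parts of measure $1/N$. This is an $N$-equipartition in which every hyperplane avoids at least $mk_0\ge k$ cells. ∎

## 7. The lower bound in Theorem 1

We follow [9]. Let $\nu$ be the uniform probability measure on $S^d$, and let $c(\tau)$ be the measure of a cap of angular radius $\tau\le\pi/2$. The substitution $\sin\phi=\sin\tau\sin\psi$, for which $\cos\psi\le\cos\phi$, gives
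$$c(\tau)=\frac{\int_0^\tau\sin^{d-1}\phi\,d\phi}{2\int_0^{\pi/2}\sin^{d-1}\psi\,d\psi}\le\frac12\sin^d\tau .$$

Let $\mu$ be the central projection to $\{1\}\times\mathbb R^d$ of the uniform probability measure on the upper hemisphere. Its density is proportional to $(1+|x|^2)^{-(d+1)/2}$. Suppose that $\mu$ has a convex partition into $N$ cells of equal measure, with every hyperplane avoiding at least $k$ cells. Each cell corresponds to a set $C\subset S^d$ with $\nu(C)=1/(2N)$. Define $\tau$ by $c(\tau)=1/(2N)$.

Lévy's isoperimetric inequality says that, among sets of given measure, caps have the smallest neighbourhoods. Hence the set
$$C^\circ=\{y\in S^d:\langle y,z\rangle\le0\text{ for all }z\in C\},$$
which is the complement of the open $\pi/2$-neighbourhood of $C$, has measure at most $c(\pi/2-\tau)$.

The hyperplane $\{x:\langle(1,x),y\rangle=0\}$ avoids the cell only if $y\in\pm C^\circ$. Averaging over $y$ gives $k\le2Nc(\pi/2-\tau)$. Therefore
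$$\frac1N\le\sin^d\tau,\qquad\frac kN\le\cos^d\tau .$$
Raising both inequalities to the power $2/d$ and adding gives $N\ge(1+k^{2/d})^{d/2}$. This completes the proof of Theorem 1. ∎
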